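# Belyi's theorem for morphisms of $p$-adic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonconstant meromorphic function on a quasi-smooth affinoid curve over $\mathbb C_p$ is the restriction of a rational function on a projective curve, obtained by adding open discs, whose new critical values all lie in $\{0,1,\infty\}$. The main tools are Runge's theorem and a surgery which replaces a small disc around a critical point by a piece of a Belyi map. We deduce that every smooth $\mathbb C_p$-analytic space of dimension $n$ is locally isomorphic to a finite étale cover of $M_{0,n+3}$. For targets of genus at least two over $\overline{\mathbb Q}_p$, we show that the parity imposed by the Riemann–Hurwitz formula is the only obstruction to projectivizing a morphism without new ramification.

## 0. Introduction

A finite morphism from a smooth projective curve to $\mathbb P^1$ is a *Belyi map* if its critical values lie in $\{0,1,\infty\}$. By Belyi's theorem [Bel80], every curve over $\overline{\mathbb Q}$ carries one. These maps are rigid, and up to isomorphism there are only countably many of them.

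This article shows that, from the point of view of $p$-adic analysis, they are nevertheless completely flexible. Let $Y$ be a quasi-smooth affinoid curve over $\mathbb C_p$ and $\varphi:Y\to X$ a nonconstant morphism to a projective curve. A *projectivization* of $\varphi$ is a finite morphism $\varphi':Y'\to X$ extending $\varphi$, where $Y'$ is a smooth projective curve containing $Y$ as an affinoid domain. We prove the following.

* If $X=\mathbb P^1$, there is a projectivization such that $Y'-Y$ is a finite union of open discs and every critical point in $Y'-Y$ lies over $0$, $1$ or $\infty$ (Theorem 5.1.1). Thus every analytic function without critical points is the restriction of a Belyi map.
* In any dimension $n$, every étale analytic morphism to $M_{0,n+3}$ is locally the restriction of an algebraic finite étale cover (Theorem 5.1.2). These covers are therefore local models for all smooth $\mathbb C_p$-analytic spaces.
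* If $X$ has genus at least two and is defined over $\overline{\mathbb Q}_p$, there is a projectivization which is étale outside $Y$ if and only if $\sum_{P\in Y}(e_P-1)$ is even (Theorem 5.1.3).

Finite morphisms of affinoid curves have projectivizations by a theorem of Garuti [Gar96], which gives no control over the added curves or the new branch points. This is the difficulty that Bojković [Boj16] circumvents with Runge's theorem in proving his Riemann–Hurwitz formula. His formula also shows that the added components cannot in general be discs mapping onto discs [Boj16, §5.7]. In our theorem they are discs, but they may map onto all of $\mathbb P^1$.

Over $\mathbb C$, the flexibility of Belyi maps was shown by Bishop [Bis14] and Bishop–Rempe [BR21] with quasiconformal methods. We know of no earlier $p$-adic counterpart; Mochizuki's noncritical Belyi maps [Moc04] keep given points away from the critical fibres but do not prescribe the map. Étale covers of moduli spaces of curves were proposed by Bogomolov and Husemöller [BH00] as the setting for a Belyi theorem in higher dimension, and Theorem 5.1.2 is a local $p$-adic theorem of this kind.

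The closest $p$-adic work concerns *resolution of nonsingularities*, due to Tamagawa [Tam04], Lepage [Lep13] and Mochizuki–Tsujimura [MTs23]. It produces étale covers whose stable reduction has a component above a given point, without prescribing the cover there. Recently, for projective curves of genus at least two over $\overline{\mathbb Q}_p$, nontrivial étale covers having the exterior of finitely many small discs as a sheet were constructed in [OAI26]. Our *plugs* are a local version of such covers, and we owe the idea of an exterior sheet to that work. Theorems 5.1.1 and 5.1.2 use none of these results. Theorem 5.1.3 uses [MTs23].

An example shows the mechanism. Let $p$ be odd, let $n$ be a high power of $p$, and put
$$
\beta_n(z)=z\left(\frac{1+z+n(1-z)}{1+z-n(1-z)}\right)^n,\qquad\text{so that}\qquad
\frac{\beta_n'}{\beta_n}=\frac{(1-n^2)(1+z)^2}{z\big((1+z)^2-n^2(1-z)^2\big)}.
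$$
Since $\beta_n(-1)=1$, this is a Belyi map. As $n$ tends to $0$ in $\mathbb Z_p$, it converges to the identity outside any disc around $-1$, while inside that disc it takes the values $0$, $1$ and $\infty$. We may therefore branch further inside the disc without creating a fourth critical value. Seen from outside, $-1$ has become an admissible branch point, and we call it *removable*.

By projective invariance, the set of removable points is stable under harmonic conjugation, so its finite points form a field. A variant of Belyi's induction shows that this field is algebraically closed. It is also topologically closed, so it is $\mathbb C_p$. Hence every unwanted critical point can be removed.

The article is organized as follows. Section 1 recalls how curves are glued. Section 2 turns Runge's approximation into an exact projectivization. Section 3 describes the surgery, and Section 4 treats the removable points of $\mathbb P^1$. The main theorems are stated and proved in Section 5. The last section gives consequences for reduction to characteristic $p$.

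## 1. Discs, caps and gluing

### 1.1. Base field

Throughout, $k$ is a complete, algebraically closed valued extension of $\mathbb Q_p$. We use Berkovich spaces and identify algebraic varieties with their analytifications. Projective curves are smooth, and connected unless we say otherwise. An *affinoid curve* is a connected, quasi-smooth, strictly $k$-affinoid space of dimension one. All radii belong to $|k^\times|$. A set such as $\{|z|>\delta\}\subset\mathbb P^1$ includes $\infty$.

For a nonconstant morphism of curves, $e_P$ is the ramification index at a $k$-point $P$. We call $P$ *critical* if $e_P>1$.

Every affinoid curve $Y$ has a *simple projectivization*: a projective curve $Y'\supset Y$ such that $Y'-Y$ is a finite disjoint union of open discs [vdP80].

### 1.2. Roots of functions on a disc

**Lemma 1.2.1.** *(i) If $u$ is invertible on the open or closed disc of radius $R$ with coordinate $t$, and $u(0)=1$, then $|u-1|\le |t|/R$.*

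*(ii) Let $h\neq0$ be meromorphic on $\{|t|<R\}$, with finitely many zeros and poles, all of order divisible by $N$. Then $h$ is an $N$-th power on $\{|t|<|pN|R\}$. If $p\nmid N$, it is an $N$-th power on the whole disc.*

*Proof.* Part (i) is read off the valuation polygon. For (ii), write $h=q^Nu$ with $q\in k(t)$ and $u$ as in (i). The binomial series for $u^{1/N}$ converges where $|u-1|<|pN|$, and where $|u-1|<1$ if $p\nmid N$. ∎

### 1.3. Caps

A *cap* is a curve $W$ isomorphic to the complement of a closed disc in a projective curve $C$. The genus of $C$ depends only on $W$, and is zero exactly when $W$ is an open disc. A *collar* of $W$ is an open annulus with compact complement, one of whose ends is the end of $W$.

A compact, separated, smooth curve without boundary is projective [FM86], and morphisms between projective curves are algebraic. We apply this in two ways.

First, suppose a collar of $W$ is identified with $\{\delta<|z|<r\}$, with $|z|\to r$ at the end of $W$. Gluing $\{|z|>\delta\}\subset\mathbb P^1$ to it gives a projective curve $C$ with $W=C-\{|z|\ge r\}$.

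Second, let $\Delta$ be an open disc in a projective curve $Z$. Suppose a collar $\Delta-B$ of $\Delta$ is identified with a collar of $W$, the end of $\Delta$ corresponding to the end of $W$. Gluing $Z-B$ to $W$ along the collars gives a projective curve, which we say is obtained by *replacing $\Delta$ with $W$*. Its genus is $g(Z)+g(W)$, as one sees on a triangulation. In particular, replacing a small disc inside an open disc by another disc gives an open disc. In the same way, two disjoint discs can be replaced by the complement of two disjoint closed discs in a projective curve.

## 2. Projectivizations of morphisms

### 2.1. An exact form of Runge's theorem

Let $Y_0$ be a simple projectivization of an affinoid curve $Y$. Runge's theorem says that the ring $R$ of rational functions on $Y_0$ without poles in $Y$ is dense in $\mathcal O(Y)$; see [Boj16, §5.2]. A Krasner-type argument absorbs the error of approximation into an automorphism of $Y$.

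**Lemma 2.1.1.** *Let $\varphi:Y\to\mathbb P^1$ be nonconstant. There are a rational function $h$ on $Y_0$ and an automorphism $\alpha$ of $Y$ with $h|_Y=\varphi\circ\alpha$. One can take $h-\varphi$ holomorphic on $Y$ and arbitrarily small.*

*Proof.* Give $A=\mathcal O(Y)$ the supremum norm, with unit ball $A^\circ$. Choose a nonzero bounded derivation $\partial$ of $A$. After multiplying it by a suitable element of $A$, we have
$$g:=\partial\varphi\in A^\circ,\qquad \|\partial\|\le|p|^2.$$
Since $k$ has characteristic zero, $g\neq0$.

We have $|n!|\ge|p|^{n-1}$ for $n\ge1$. So for $w\in A^\circ$ the series
$$\alpha_w^*(a)=\sum_{n\ge0}\frac{w^n\,\partial^na}{n!}$$
converges, and $\|\alpha_w^*-\mathrm{id}\|<1$. It is multiplicative by the Leibniz rule, and thus defines an automorphism $\alpha_w$ of $Y$. The same formula computes $\alpha_w^*\varphi$, as one checks by writing $\varphi$ as a quotient of elements of $A$. For $w=gv$ with $v\in A^\circ$ it gives
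$$
\alpha_w^*\varphi=\varphi+g^2\Big(v+\sum_{n\ge2}c_nv^n\Big),\qquad c_n=\frac{g^{n-2}\,\partial^{n-1}g}{n!},\qquad\|c_n\|\le|p|^{n-1}.
$$
By the contraction principle, the expression in parentheses takes every value in $A^\circ$. Hence every element of $\varphi+g^2A^\circ$ has the form $\varphi\circ\alpha$.

Choose a nonzero $b\in R$ with $b\varphi\in A$, and put $I=bg^2A$. This ideal is closed and of finite codimension. Since $R$ is dense, the map $R\to A/I$ is onto, and it has a continuous linear section. Correcting approximations by this section shows that $R\cap(b\varphi+I)$ is dense in $b\varphi+I$.

Multiplication by $bg^2$ is a homeomorphism $A\to I$. So $R$ contains elements $b\varphi+bg^2u$ with $\|u\|$ arbitrarily small. Take $h=\varphi+g^2u$. ∎

**Corollary 2.1.2.** *Every nonconstant morphism $\varphi:Y\to X$ to a projective curve has a projectivization. If $X=\mathbb P^1$, its source can be taken to be a simple projectivization of $Y$.*

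*Proof.* If $X=\mathbb P^1$, embed $Y$ in $Y_0$ by $\alpha^{-1}$ and use $h$.

In general, choose a finite morphism $t:X\to\mathbb P^1$ and extend $t\circ\varphi$ to $Y_0\to\mathbb P^1$ in this way. Let $Z$ be the normalization of $Y_0\times_{\mathbb P^1}X$. Since $Y$ is normal, the graph of $\varphi$ lifts to a section over $Y$ of the finite morphism $Z\to Y_0$. This section is a closed immersion of $Y$ into the normal curve $Z\times_{Y_0}Y$, so it is an isomorphism onto a connected component. The component of $Z$ containing it is the required projectivization. ∎

## 3. Plugs

### 3.1. Definition

Let $X$ be a projective curve and $S\subset X(k)$ any subset.

**Definition 3.1.1.** An *$S$-plug* of an open disc $D\subset X$ is a cap $W$ with a morphism $\psi:W\to X$ such that:

1. $\psi$ maps a collar of $W$ isomorphically onto a collar of $D$, the end of $W$ going to the end of $D$;
2. all critical values of $\psi$ lie in $S$.

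The plug is *rational* if $W$ is an open disc and $\psi^{-1}(S)\neq\emptyset$.

The image of $\psi$ need not be contained in $D$. A plug of a small disc gives a plug of any larger disc, in the following form.

**Lemma 3.1.2.** *Let $D=\{|z|<r\}\subset X$, let $\delta<r$, and let $(W_0,\psi)$ be an $S$-plug of $\{|z|<\delta\}$. There is a projective curve $C$ of the same genus as $W_0$ which contains $W_0$ and, disjoint from it, the disc $\{|z|>\delta\}$ of $\mathbb P^1$. The map $\psi$ extends to an $S$-plug*
$$\psi:W=C-\{|z|\ge r\}\longrightarrow X$$
*of $D$, given by $z\mapsto z$ on $\{\delta<|z|<r\}$.*

*Proof.* For some $\delta'<\delta$, the map $\psi$ identifies a collar of $W_0$ with $\{\delta'<|z|<\delta\}$. Glue $\{|z|>\delta'\}$ to this collar and extend $\psi$ by $z\mapsto z$. ∎

### 3.2. Removing critical points

**Lemma 3.2.1.** *Let $Z$ be an open subset of a possibly disconnected projective curve, and $\varphi:Z\to X$ a morphism which is nonconstant on each component. Let $P\in Z(k)$, $a=\varphi(P)$ and $e=e_P\geq1$.*

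*(i) Suppose every open disc containing $a$ has a rational $S$-plug. Then any small enough open disc $\Delta\ni P$ can be replaced by an open disc $W_1$ so that $\varphi|_{Z-\Delta}$ extends over $W_1$. The critical values of the extension on $W_1$ lie in $S$, and some point of $W_1$ maps into $S$.*

*(ii) Suppose every open disc containing $a$ has a $\emptyset$-plug of positive genus. Let $P'\ne P$ satisfy $\varphi(P')=a$ and $e_{P'}=e$. Then there are arbitrarily small open discs $\Delta\ni P$ and $\Delta'\ni P'$ which can be replaced together by a curve $W_1$, so that $\varphi|_{Z-(\Delta\cup\Delta')}$ extends to a morphism which is étale on $W_1$.*

*Proof.* In case (ii) put $S=\emptyset$. Choose a coordinate $z$ centred at $a$. There is a coordinate $w$ centred at $P$ with $z\circ\varphi=w^e$. Write $\Delta=\{|w|^e<r\}$, and in case (ii) define $\Delta'$ in the same way.

Choose $\delta$ so small that $\delta_1:=\delta/|2ep^2|<r$. Apply Lemma 3.1.2 to a plug of $\{|z|<\delta\}$ of the given kind. We obtain $C$, $W$ and $\psi$, and a point $\infty\in C$.

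We shall construct a finite morphism of projective curves $\pi:C_1\to C$ with two properties:

* it is étale over the complement of $\{\infty\}\cup\psi^{-1}(S)$;
* over $\{|z|>\delta_1\}$ it consists of one copy of $w\mapsto w^e$ in case (i), and of two disjoint copies in case (ii).

Given $\pi$, put $W_1=\pi^{-1}(W)$. At each end of $W_1$ lies the annulus $\{\delta_1<|w|^e<r\}$, on which $z\circ\psi\circ\pi=w^e$. So we can glue in $W_1$ by means of $w$ and extend $\varphi$ by $\psi\circ\pi$. The critical values of $\psi\circ\pi$ lie in $S$.

*Case (i).* Here $C\simeq\mathbb P^1$, and $W_0$ contains a point $c$ of $\psi^{-1}(S)$. Let $s$ be a coordinate on $C$ with its zero at $c$ and its pole at $\infty$, and define $\pi$ by $y^e=s$. The function $s/z$ is invertible on $\{|z|>\delta\}$. By Lemma 1.2.1 it has the form $v^e$ on $\{|z|>\delta_1\}$, and then $w=y/v$ satisfies $w^e=z$. Since $C_1\simeq\mathbb P^1$, the curve $W_1$ is an open disc. It contains the point above $c$.

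*Case (ii).* Since $g(C)>0$, there is a connected étale double cover $C_2\to C$. It is obtained by taking the square root of a function with even divisor. By Lemma 1.2.1 it splits over $\{|z|>\delta/|2p|\}$ into two discs, with centres $\infty_1$ and $\infty_2$.

The group $\mathrm{Pic}^0(C_2)$ is divisible, so there is a rational function $h$ on $C_2$ with
$$\operatorname{div}h\equiv[\infty_2]-[\infty_1]\pmod e.$$
Let $C_1\to C_2$ be the cover $y^e=h$, which is étale away from $\infty_1$ and $\infty_2$. Apply Lemma 1.2.1 to $h/z$ on the first disc and to $hz$ on the second. Over $\{|z|>\delta_1\}$, both parts of the cover are then given by $w^e=z$. ∎

## 4. Removable points of the projective line

### 4.1. Formal properties

**Definition 4.1.1.** Let $S\subset\mathbb P^1(k)$. A point of $\mathbb P^1(k)$ is *$S$-removable* if every open disc containing it has a rational $S$-plug. We denote the set of these points by $\Lambda(S)$.

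By Lemma 3.1.2 it is enough to consider small discs.

**Lemma 4.1.2.** *(i) The set $\Lambda(S)$ is closed and contains $S$. The operation $\Lambda$ preserves inclusions and commutes with $\mathrm{PGL}_2(k)$.*

*(ii) $\Lambda(\Lambda(S))=\Lambda(S)$.*

*(iii) If $f$ is a nonconstant rational function with critical values in $S$, then $f\big(\Lambda(f^{-1}(S))\big)\subset\Lambda(S)$.*

*Proof.* (i) A disc which meets $S$ is a rational plug of itself. An open disc containing a limit of points of $\Lambda(S)$ contains a point of $\Lambda(S)$, and so has a rational plug. The rest is clear.

(ii) Let $(W,\psi)$ be a rational $\Lambda(S)$-plug of $D$. Its critical points lie in the compact complement of a collar, so they are finite in number. Consider them together with one point of $\psi^{-1}(\Lambda(S))$, and shrink the collar to avoid all these points. Apply Lemma 3.2.1(i) at each of them, in disjoint discs which miss the collar. The result is a rational $S$-plug of $D$.

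(iii) Let $b\in\Lambda(f^{-1}(S))$. If $b$ is critical, then $f(b)\in S$. Otherwise $f$ maps each small open disc $D\ni b$ isomorphically onto an open disc. If $(W,\psi)$ is a rational $f^{-1}(S)$-plug of $D$, then $(W,f\circ\psi)$ is a rational $S$-plug of $f(D)$. ∎

### 4.2. The point $-1$

The maps $\beta_n$ of the introduction require $p$ odd. The following variant works for all $p$.

**Lemma 4.2.1.** *The point $-1$ belongs to $\Lambda(\{0,1,\infty\})$.*

*Proof.* Fix $\delta<1$ and a power $n$ of $p$ with $|n|<|4|\delta^2$. For $0<|s|\le1$ consider
$$
\gamma(u)=u^n\Big(1+\frac{ns}{u-1}\Big),\qquad
\frac{\gamma'}{\gamma}=n\,\frac{(u-1)(u-1+ns)-su}{u(u-1)(u-1+ns)}.
$$
The critical points of $\gamma$ which are not zeros or poles are the roots of
$$(u-1)^2=s\big(u-n(u-1)\big).\tag{1}$$
The product of the two roots is $1-ns$. At either root we have
$$\gamma(u)=u^n\kappa(u),\qquad\text{where}\quad\kappa(u)=(1-n+n/u)^{-1}.$$

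We choose $s$ so that the two critical values coincide and are close to $-1$. For a variable $t$ on the circle $|t|=1$, put
$$s=\frac{(t-1)^2}{t-n(t-1)},\qquad t'=\frac{1-ns}{t}.$$
Then $t$ and $t'$ are the roots of (1), and
$$\frac{t^n\kappa(t)}{t'^{\,n}\kappa(t')}=t^{2n}\rho(t),\qquad \rho=\frac{\kappa(t)}{(1-ns)^n\kappa(t')}.$$

In $k\langle t,t^{-1}\rangle$ we have $\|\rho-1\|\le|n|<|4|$. Hence $\rho=\rho_1^2$ with $\|\rho_1-1\|\le|n/2|$. The function $t^n\rho_1+1$ reduces to $t^n+1$, so it is not a unit. Let $t$ now be one of its zeros.

Then $|t^n+1|\le|n/2|<|2|$, so $t\neq1$ and $0<|s|\le1$. Since $t^{2n}\rho(t)=1$, the two critical values are equal to the same number $\lambda=t^n\kappa(t)$, and $|\lambda+1|\le|n/2|<\delta$. Thus $\beta=\gamma/\lambda$ is a Belyi map.

On its source take the coordinate $z=-1-ns/(u-1)$, so that
$$\beta=z\cdot(-u^n/\lambda).$$
Where $|z+1|\ge\delta$ we have $|u^n-1|\le|u-1|\le|n|/\delta<\delta$, and therefore $|\beta/z-1|<\delta$. For finite $z$ in this region it follows that
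$$|\beta-z|<|z+1|.$$
So $\beta$ is an automorphism of each annulus $\{\delta<|z+1|<r\}$, preserving its ends. Also $\beta$ has a pole at $z=-1$. Its restriction to $\{|z+1|<r\}$ is thus a rational plug of this disc, for every $r>\delta$. Since $\delta$ is arbitrary, the lemma follows. ∎

### 4.3. The field of removable points

If $S$ contains $0,1,\infty$, let $k_S$ be the smallest complete, algebraically closed subfield of $k$ containing $S-\{\infty\}$. For $S=\{0,1,\infty\}$ it is $\mathbb C_p$.

**Theorem 4.3.1.** *If $S$ contains $0,1,\infty$, then $\mathbb P^1(k_S)\subset\Lambda(S)$.*

*Proof.* Call $T\subset\mathbb P^1(k)$ *saturated* if it contains $0,1,\infty$ and $\Lambda(T)=T$. We first show, by the classical constructions of von Staudt, that $F=T-\{\infty\}$ is then a field.

By Lemma 4.2.1 and projective invariance, $T$ is stable under the involution of $\mathbb P^1$ fixing any two distinct points of $T$. The involution fixing $x$ and $\infty$ is $w\mapsto2x-w$. The one fixing $x,y\in F$ sends $\infty$ to $(x+y)/2$. So $F$ is an additive group stable under halving.

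The involution fixing $\pm1$ is $w\mapsto1/w$, so $F$ is stable under inversion. For $x\neq0,1$, the identity
$$x^2=x+\Big(\frac1{x-1}-\frac1x\Big)^{-1}$$
shows that $F$ is stable under squaring. Hence it is stable under products and is a field.

Next we show that $F$ is algebraically closed. Otherwise, choose $a\in k-F$ algebraic over $F$ of least degree $d$, with minimal polynomial $f$. As in Belyi's argument, the roots of $f'$ have smaller degree, so they lie in $F$. Thus the critical values of $f$ lie in $T$.

By Lemma 4.1.2(iii), the set $f^{-1}(T)$ is saturated. Its finite points therefore form a field, which contains $F$ and $a$. This means that
$$f(a+x)\in F\qquad\text{for all }x\in F.$$
By interpolation, the polynomial $f(a+X)$ has coefficients in $F$. Its coefficient of $X^{d-1}$ is $da$ plus an element of $F$. So $a\in F$, a contradiction.

Finally, $\Lambda(S)$ is saturated and closed by Lemma 4.1.2. Its finite points form a complete, algebraically closed field containing $S-\{\infty\}$. ∎

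## 5. Projectivization with prescribed ramification

### 5.1. The main theorems

**Theorem 5.1.1.** *Let $S\subset\mathbb P^1(k)$ be a finite set containing $0,1,\infty$, and assume $k=k_S$; for example, $k=\mathbb C_p$ and $S=\{0,1,\infty\}$. Let $\varphi:Y\to\mathbb P^1$ be a nonconstant morphism from an affinoid curve. Then there are a simple projectivization $Y'$ of $Y$ and a finite morphism $\varphi':Y'\to\mathbb P^1$ extending $\varphi$, all of whose critical points in $Y'-Y$ lie over $S$.*

Over $\mathbb C_p$, put
$$M_n=M_{0,n+3}=\{(x_1,\dots,x_n)\in(\mathbb A^1-\{0,1\})^n:\ x_i\ne x_j\text{ for }i\neq j\}.$$
In the next statement, étale and smooth are meant in the sense of [Ber93].

**Theorem 5.1.2.** *Let $Y\to M_n$ be an étale morphism of $\mathbb C_p$-analytic spaces. Every point of $Y$ has an open neighbourhood which is isomorphic, over $M_n$, to an open subset of an algebraic finite étale cover of $M_n$. In particular, every smooth $\mathbb C_p$-analytic space of pure dimension $n$ is locally isomorphic to such covers.*

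**Theorem 5.1.3.** *Let $X$ be a projective curve of genus at least two over $\mathbb C_p$ which is defined over $\overline{\mathbb Q}_p$. A nonconstant morphism $\varphi:Y\to X$ from an affinoid curve has a projectivization which is étale outside $Y$ if and only if $\sum_{P\in Y(\mathbb C_p)}(e_P-1)$ is even.*

### 5.2. Morphisms to the projective line

*Proof of Theorem 5.1.1.* By Corollary 2.1.2, $\varphi$ extends to a finite morphism on a simple projectivization $Y_0$. By Theorem 4.3.1, all its critical values are $S$-removable. Apply Lemma 3.2.1(i) at the finitely many critical points in $Y_0-Y$, using disjoint small discs contained in $Y_0-Y$. By §1.3 the resulting curve is projective, and each component of the complement of $Y$ is still an open disc. ∎

**Remark 5.2.1.** Two critical values would not suffice, since covers of $\mathbb P^1$ branched at two points have genus zero. The theorem also fails in residue characteristic zero. There a Belyi map splits over a residue disc disjoint from $\{0,1,\infty\}$. So it cannot extend a map $z\mapsto a+cz^2$, with $c\ne0$, from the circle $|z|=1$ into such a disc.

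Because the genus is preserved, the construction also gives approximation by rational functions.

**Corollary 5.2.2.** *Let $k=\mathbb C_p$ and let $S\subset\mathbb P^1(k)$ consist of three points. Let $Y\subset\mathbb A^1$ be a connected affinoid domain, and $\varphi\in\mathcal O(Y)$ a nonconstant function whose critical values, if any, lie in $S$. Then $\varphi$ is a uniform limit on $Y$ of rational functions with critical values in $S$. If $S\cap Y=\emptyset$, these can be chosen to map $S$ into $S$, and so to be postcritically finite.*

*Proof.* By Lemma 2.1.1 we may assume that $\varphi$ is a rational function. By Theorem 4.3.1 and projective invariance, every point is $S$-removable.

Consider one application of Lemma 3.2.1(i) in a disc $\Delta\subset\mathbb P^1$ of small chordal radius $\varepsilon$. It gives a curve $Z$ of genus zero and an embedding $\iota:\mathbb P^1-\Delta\to Z$. After an isometric change of coordinate, $\Delta=\{|z|<\varepsilon\}$. Identify $Z$ with $\mathbb P^1$ so that $0\in W_1$ and $\iota(z)/z\to1$ as $z\to\infty$. Then $\iota(z)/z$ is invertible on $\{|z|\ge\varepsilon\}$. Hence $W_1=\{|z|<\varepsilon\}$, and $|\iota(z)-z|\le\varepsilon$ by Lemma 1.2.1(i).

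Do this successively at all critical points outside $Y$, with $\varepsilon$ smaller than their distances from each other and from $Y$. We obtain a rational function $\beta$ with critical values in $S$, and an embedding $\iota$ of $Y$ with $\beta\circ\iota=\varphi$. The map $\iota$ moves points by at most $\varepsilon$ in the chordal metric.

If $S\cap Y=\emptyset$, include the points of $S$ among those treated. Each $s\in S$ is then within $\varepsilon$ of a point $c_s\in\beta^{-1}(S)$. Precompose $\beta$ with the Möbius transformation sending each $s$ to $c_s$, and change $\iota$ accordingly. This transformation tends to the identity with $\varepsilon$, and now $\beta(S)\subset S$.

Finally, $Y(k)$ is a union of open discs of a fixed radius $r_0$. Once $\|\iota-\mathrm{id}\|_Y<r_0$, the map $\iota$ sends each of them bijectively onto itself. Hence $\beta|_Y=\varphi\circ\iota^{-1}$, and
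$$\|\beta-\varphi\|_Y\le r_0^{-1}\,\|\varphi\|_Y\,\|\iota-\mathrm{id}\|_Y.$$
This tends to zero with $\varepsilon$. ∎

### 5.3. Higher dimension

We use two known results. Here $\pi_1$ is the algebraic étale fundamental group, and $G_L$ is the absolute Galois group of a field $L$.

**(a)** For a point $x$ of an analytic space, taking the fibre at $x$ is an equivalence from finite étale covers of the germ at $x$ to finite étale schemes over $\mathscr H(x)$ [Ber93, Theorem 3.4.1].

**(b)** The fundamental group of a geometric fibre of the projection $M_n\to M_{n-1}$ injects into $\pi_1(M_n)$ [MTa08, Proposition 2.2].

**Lemma 5.3.1.** *For every point $x$ of the analytic space $M_n$, the homomorphism $G_{\mathscr H(x)}\to\pi_1(M_n)$ is injective.*

*Proof.* First let $k$ and $S$ be as in Theorem 5.1.1, and let $\xi$ be a point of $\mathbb P^1_k-S$. We claim that
$$G_{\mathscr H(\xi)}\longrightarrow\pi_1(\mathbb P^1_k-S)\tag{2}$$
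is injective. Let $L/\mathscr H(\xi)$ be a finite extension. By (a) there are an affinoid curve $Y$, a morphism $Y\to\mathbb P^1_k-S$ without critical points, and a point $y\in Y$ over $\xi$ with $\mathscr H(y)=L$. Theorem 5.1.1 embeds $Y$ in a finite étale cover of $\mathbb P^1_k-S$. So $\operatorname{Spec}L$ occurs in the fibre of this cover at $\xi$, and the kernel of (2) fixes $L$. This proves the claim.

We now argue by induction on $n$, the case $n=0$ being trivial. Let $\Omega$ be the completion of an algebraic closure of $\mathscr H(x)$. Let $\sigma$ lie in the kernel, and extend it continuously to $\Omega$. Let $b\in M_{n-1}$ be the image of $x$, and let $k\subset\Omega$ be the completed algebraic closure of $\mathscr H(b)$. By induction, $\sigma$ fixes $k$.

The fibre of $M_n$ over $\operatorname{Spec}k$ is $\mathbb P^1_k-S$, where
$$S=\{0,1,\infty,x_1(b),\dots,x_{n-1}(b)\}.$$
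The $x_i(b)$ generate a dense subfield of $\mathscr H(b)$ over $\mathbb C_p$, so $k=k_S$.

The last coordinate $x_n(x)\in\Omega$ defines a point $\xi$ of this fibre. The field $\mathscr H(\xi)$ is the closure of $k(x_n(x))$ in $\Omega$, so it contains $\mathscr H(x)$ and is fixed by $\sigma$. Thus $\sigma$ is the restriction of an element $\sigma'\in G_{\mathscr H(\xi)}$, whose image under
$$G_{\mathscr H(\xi)}\longrightarrow\pi_1(\mathbb P^1_k-S)\longrightarrow\pi_1(M_n)$$
is trivial. Both arrows are injective, by (2) and (b). Hence $\sigma'=1$ and $\sigma=1$. ∎

*Proof of Theorem 5.1.2.* Let $y\in Y$ have image $x$. By Lemma 5.3.1, $G_{\mathscr H(x)}$ is a closed subgroup of $\pi_1(M_n)$. Its open subgroup $G_{\mathscr H(y)}$ is therefore its intersection with an open subgroup of $\pi_1(M_n)$. The corresponding cover $M'$ has a point $y'$ over $x$ with $\mathscr H(y')\simeq\mathscr H(y)$ over $\mathscr H(x)$. By (a), the germs $(Y,y)$ and $(M',y')$ are isomorphic over $M_n$.

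For the last assertion, a smooth space is locally étale over $\mathbb A^n$. A general translation moves any given point of $\mathbb A^n$ into $M_n$. ∎

### 5.4. Targets of genus at least two

Let $X$ be as in Theorem 5.1.3. We use the following form of resolution of nonsingularities.

**Theorem 5.4.1** (Mochizuki–Tsujimura [MTs23, Theorem A]). *For every type 2 point $x\in X$ there is a connected finite étale Galois cover $Z\to X$ such that some point above $x$ corresponds to an irreducible component of the stable reduction of $Z$.*

Such a point of $Z$ has no neighbourhood which is an open disc. The next lemma is a weak form of the theorem of [OAI26]. We derive it from Theorem 5.4.1 for completeness.

**Lemma 5.4.2.** *Every open disc $D\subset X$ has a $\emptyset$-plug of positive genus.*

*Proof.* Choose an open disc $D_1$ and a closed disc $B$ with $D_1\subset B\subset D$, and put $U=X-D_1$. We first find a connected finite étale Galois cover in which the preimage of $U$ is disconnected.

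Take $Z\to X$ from Theorem 5.4.1 for a point of $D_1$, and suppose that the preimage $V$ of $U$ is connected. Some component $E$ of $Z-V$ is not a disc. It is a wide open curve, with disjoint annuli $A_1,\dots,A_m$ at its ends. The open set
$$O=(Z-E)\cup A_1\cup\dots\cup A_m$$
is connected, and $Z=O\cup E$.

If $m\ge2$, glue the trivial double covers of $O$ and $E$, exchanging the sheets over $A_1$ only.

If $m=1$, then $E$ is a cap of positive genus. Complete it to a projective curve $C$ by gluing a disc along $A_1$. Take a connected cyclic étale cover of $C$ of prime degree $\ell\ne p$. By Lemma 1.2.1 it splits over the added disc. So it splits over $A_1$, and it cannot split over $E$. Glue its restriction to $E$ with the trivial cover of $O$.

In both cases we get a connected étale cover of $Z$, of degree greater than one, which splits over $V$. Its Galois closure over $X$ has the required property. Rename this closure $Z$.

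Let $H$ be the stabilizer in $\mathrm{Gal}(Z/X)$ of one component of the preimage of $U$. Then $Z'=Z/H\to X$ has degree greater than one and admits a section $\sigma$ over $U$. The curve $W=Z'-\sigma(X-D)$ is a cap with collar $\sigma(D-B)$, so it is a $\emptyset$-plug of $D$. Since $Z'$ is obtained from $X$ by replacing $D$ with $W$, we have $g(W)=g(Z')-g(X)>0$. ∎

*Proof of Theorem 5.1.3.* By the Riemann–Hurwitz formula, the total ramification of a finite morphism of projective curves is even. This gives necessity.

Conversely, take a projectivization $\varphi_0:Y_0\to X$ from Corollary 2.1.2. Let $P_1,\dots,P_m$ be its critical points outside $Y$, with indices $e_i$. We may assume $m\ge1$. By the hypothesis and the Riemann–Hurwitz formula, $\sum(e_i-1)$ is even.

In the symmetric group on $\sum e_i$ letters, choose disjoint cycles $c_i$ of lengths $e_i$. For each point $a$ among the $\varphi_0(P_i)$, let $\tau_a$ be the product of the $c_i$ with $\varphi_0(P_i)=a$. The product of all the $\tau_a$ is even, so it is a commutator [Ore51].

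Since $g(X)\ge1$, the Riemann existence theorem gives a finite morphism $\varphi_1:Y_1\to X$, with $Y_1$ possibly disconnected, whose local monodromies are the $\tau_a$. Its critical points can be listed as $P'_1,\dots,P'_m$, with $\varphi_1(P_i')=\varphi_0(P_i)$ and $e_{P'_i}=e_i$.

By Lemma 5.4.2 we can apply Lemma 3.2.1(ii) to each pair $P_i,P_i'$ in $Y_0\sqcup Y_1$, using disjoint discs which miss $Y$. The resulting projective curve contains $Y$, is finite over $X$, and is étale outside $Y$. Its component containing $Y$ is the required projectivization. ∎

**Remark 5.4.3.** When $\varphi$ has no critical points, the theorem says that $\varphi$ lifts to an embedding in a finite étale cover of $X$. This is a $p$-adic analogue of Scott's theorem on surface groups [Sco78].

## 6. Reduction to characteristic $p>0$

In this section $k=\mathbb C_p$. As in [Boj16, §6], we treat separable and inseparable morphisms together.

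**Corollary 6.0.1.** *Let $\widetilde\varphi$ be a nonconstant rational function on a smooth projective curve $\widetilde C$ over $\overline{\mathbb F}_p$. There are a curve $C$ with a smooth model whose special fibre is $\widetilde C$, and a Belyi map $C\to\mathbb P^1$ which, as a rational function on this model, restricts to $\widetilde\varphi$.*

*Proof.* Lift $\widetilde C$ to a projective curve with good reduction, and let $\eta$ be the point corresponding to its special fibre. Choose a rational function $h$ with residue $\widetilde\varphi$ at $\eta$. Let $Y$ be the complement of a nonempty finite union of residue discs containing all critical points of $h$.

Apply Theorem 5.1.1 to $h|_Y$. In the resulting curve $C$, the complement of $\eta$ is a disjoint union of open discs. So $\eta$ defines a smooth model of $C$, with special fibre $\widetilde C$. ∎

The degree of the Belyi map is in general larger than that of $\widetilde\varphi$. Its other sheets lie in finitely many residue discs.

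**Corollary 6.0.2.** *Every finite extension of $\overline{\mathbb F}_p(x_1,\dots,x_n)$ is the residue field of $\mathscr H(y)$ for some point $y$ of a finite étale cover of $M_n$ lying above the Gauss point $\eta$.*

*Proof.* Lift the minimal polynomials of successive generators. This realizes the given field as the residue field of a finite extension of $\mathscr H(\eta)$. Now use (a) and Theorem 5.1.2. ∎

For $n\geq2$, Theorem 5.1.2 is local, and we have not proved a global form.

**Question 6.0.3.** Let $n\ge2$ and let $U\subset M_n$ be a closed polydisc. Is every connected finite étale cover of $U$ a component of the restriction of an algebraic finite étale cover of $M_n$?
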